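\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\M}{\overline M_{3,n}}
\newcommand{\cM}{\overline{\mathcal M}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbf H}
\newcommand{\En}{\mathsf E}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

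\begin{document}

\title{The log minimal model program for pointed curves of genus three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hyeon and Lee interpreted every birational log canonical model of
$\overline M_3$ as a moduli space of curves. We decide, for every $n$ and
every rational $\alpha\in[0,1]$ in the birational range, whether the log
canonical model $\M(\alpha)$ is a moduli space of Gorenstein pointed
curves. It always is when $\alpha>3/8$, and for $n\ge6$ it never is when
$\alpha\le 3/8$. For $\alpha<7/10$ we construct all the models, modular or
not, from GIT quotients of a single projective $GL_3$-variety.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and preliminaries}

The Hassett--Keel program asks for modular interpretations of the varieties
\[
\overline M_{g,n}(\alpha)=\Proj\bigoplus_{m\ge0}
H^0\bigl(\cM_{g,n},\,m(K_{\cM_{g,n}}+\alpha\delta+(1-\alpha)\psi)\bigr),
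\qquad \alpha\in[0,1]\cap\mathbb Q .
\]
Hyeon and Lee \cite{HL} carried it out for $(g,n)=(3,0)$. In this article
we treat $g=3$ with any number of marked points.

Let $\cG_n$ be the stack of Gorenstein projective curves $X$ of arithmetic
genus three, with $h^0(\cO_X)=1$ and with distinct smooth points
$p_1,\dots,p_n$, such that $\omega_X(\Sigma)$ is ample. Here
$\Sigma=\sum p_i$, and $X$ may be non-reduced.

\begin{defn}\label{D:modular}
$\M(\alpha)$ is \emph{modular} if there is an irreducible open substack
$\cU\subset\cG_n$ such that the curves in $\cU$ that are not
Deligne--Mumford stable have codimension at least two, and the natural
rational map $\cU\dashrightarrow\M(\alpha)$ is a good moduli space morphism.
\end{defn}

This is the pointed form of the modularity principle of Alper, Fedorchuk and
Smyth \cite{AFS16}, with the codimension hypothesis under which they apply
it. We shall see that the log canonical divisor is big for all $\alpha\ge0$
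if $n\ge8$, and otherwise exactly for $\alpha>\alpha_n$:
\[
\begin{array}{c|cccccccc}
n&0&1&2&3&4&5&6&7\\ \hline
\alpha_n&5/9&28/53&8/17&3/8&7/23&5/22&1/7&1/20
\end{array}
\]

The first main theorem settles modularity in this whole range.

\begin{thm}\label{T:1}
Suppose that $K_{\cM_{3,n}}+\alpha\delta+(1-\alpha)\psi$ is big. Then
$\M(\alpha)$ fails to be modular in the following \emph{exceptional cases},
and is modular in all others:
\begin{enumerate}
\item $n\ge4$ and $\alpha=3/8$;
\item $n=5$ and $4/15\le\alpha\le7/23$;
\item $n\ge6$ and $\alpha<3/8$.
\end{enumerate}
\end{thm}

The second main theorem describes the models. In \S\ref{S:curves} we define
an open substack $\cY_n\subset\cG_n$. We start from plane quartics and
double covers of conics, allow cusps to be replaced by genus one tails, and
then pass $n$ times to the universal curve. Let $\cY_n(\alpha)\subset\cY_n$
be the complement of the stable base locus of the log canonical divisor.

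\begin{thm}\label{T:2}
Let $n\ge1$, and let $\alpha<7/10$ lie in the range of Theorem~\ref{T:1}.
\begin{enumerate}
\item There is a normal projective $GL_3$-variety $\overline F$, independent
of $\alpha$, whose GIT quotient for a suitable linearization is the
normalized graph of $\M\dashrightarrow\M(\alpha)$.
\item The morphism $\cY_n(\alpha)\to\M(\alpha)$ is a good moduli space over
the complement of a proper closed subset $P$, and $P=\emptyset$ outside the
exceptional cases.
\item The stack $\cY_n(\alpha)$ changes at only finitely many values of
$\alpha$, and $\cY_n(\alpha\pm\epsilon)\subset\cY_n(\alpha)$ for small
$\epsilon$.
\end{enumerate}
\end{thm}

Thus the spaces fit together as follows:
\[
\M\longleftarrow\overline F\git GL_3\longrightarrow\M(\alpha)
\longleftarrow\cY_n(\alpha).
\]
The set $P$ is where the equation of the plane quartic degenerates to zero.
We do not list the critical values of $\alpha$. The negative part of
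Theorem~\ref{T:1} concerns Definition~\ref{D:modular} only, and says nothing
about stacks of non-Gorenstein curves.

\medskip

Theorem~\ref{T:1} is known for $n=0$ by \cite{HL}. It is known for
$\alpha>2/3-\epsilon$ by Alper, Fedorchuk, Smyth and van der Wyck
\cite{AFSW,AFS17}, who prove modularity in that range in arbitrary genus.
Jensen \cite{Jen} obtained contractions of $\overline M_{3,1}$ from pointed
quartics. The program has been worked out for pointed curves of genus one by
Smyth \cite{Smy}, and for $\overline M_4$ by Ascher, DeVleming, Liu and Wang
\cite{ADLW}. Tasin and Viviani \cite{TV} give an approach by
$\Theta$-stability and a recent account of what is known.

Our proof minimizes a function on lattices of differentials, in the spirit
of the non-archimedean Kempf--Ness theory of \cite{Bur}. Several ingredients
come from elsewhere. The canonical rings of genus three and the covariant
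$T_1$ below are familiar from work of Reid and Mendes Lopes on fibred
surfaces; see \cite{CP}. Iterated universal curves appear in genus one in
\cite{LP}, and Ile \cite{Ile} extended Knudsen's stabilization beyond nodes.
The functions $\ell_\eta$ are, up to normalization, the weight functions
studied in \cite{BN}. Descent of the valuative criteria along proper
surjections is pointed out in \cite[\S1.1]{GMP}, and the twist in
\S\ref{S:gms} is modelled on \cite{XZ}.

\medskip

The ground field $k$ is algebraically closed of characteristic zero. Put
$\E=\pi_*\omega$, $\la=\det\E$, and let
$\ka=\langle\omega(\Sigma),\omega(\Sigma)\rangle$ be the Deligne pairing. On
$\cM_{3,n}$ we have $\ka=12\la-\delta+\psi$, so the log canonical divisor is
a positive multiple of
\[
L_c=\ka-c\la,\qquad c=12-\frac{13}{2-\alpha}.
\]
The values $\alpha=7/10,\ 3/8,\ 0$ correspond to $c=2,\ 4,\ 11/2$. On
$\cM_{3,n}$ the class $\ka$ is ample \cite{Cor}, each $\psi_i$ is nef, and
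$\psi$ is big. Hence the log canonical rings are finitely generated by
\cite[Corollary 1.1.2]{BCHM}. In view of the known cases we assume $n\ge1$,
and prove the theorems for $2<c\le11/2$.

\section{Gorenstein pointed curves of genus three}\label{S:curves}

\subsection{Unpointed curves}

A curve is of \emph{type $(2,4)$} if it is given in $\PP(1,1,1,2)$ by
\[
hy=Q(x_0,x_1,x_2),\qquad y^2=F(x_0,x_1,x_2),\qquad Q^2-h^2F\ne0,
\]
where $h$ is a scalar. It is a plane quartic if $h\neq0$, and a double cover
of a conic if $h=0$. The sheaf $\omega=\cO(1)$ is globally generated, and
the coordinate ring is the canonical ring. That ring deforms flatly with the
curve, so its generators and relations lift. The triples $(h,Q,F)$ therefore
form a smooth cover of an open substack of $\cG_0$. Non-nodal curves have
codimension two in it, and cuspidal quartics form the only component of that
codimension.

Let $\cY_0$ consist of the curves $X$ obtained as follows from a curve $X'$
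of type $(2,4)$. Normalize some ordinary cusps, possibly none. At each
preimage attach by a node an integral curve of arithmetic genus one, called
a \emph{tail}.

\begin{lemma}\label{L:Y0}
$\cY_0$ is a smooth irreducible open substack of $\cG_0$ of finite type. It
agrees with $\cM_3$ outside loci of codimension at least two in both. The
base locus of $\omega_X$ consists of the attaching nodes of the tails,
together with the central $\PP^1$ if there are three tails.
\end{lemma}

\begin{proof}
On a versal deformation of $X'$, write each chosen cusp as $y^2=x^3+Ax+B$.
The functions $A,B$ are part of a coordinate system. Make the base change
$A=u^4A'$, $B=u^6B'$, and blow up $(u,x,y)$ with weights $(1,2,3)$. The new
base is smooth. Over $u=0$ the cusp is replaced by the tail
$y^2=x^3+A'x+B'$, and $u$ is the smoothing parameter of the new node. The
dualizing sheaf is the pullback of the old one twisted by minus the tails,
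so in this family
\begin{equation}\label{E:tail}
\E_X=\{\eta\in\E_{X'}:\ \eta\text{ vanishes on each centre }u=x=y=0\}.
\end{equation}
Every deformation of the pointed partial normalization of $X'$ comes from a
deformation of $X'$ with $A=B=0$, by pinching the marked points. Hence our
family has surjective Kodaira--Spencer map and is versal. This gives
openness and smoothness. The general fibre over $u=0$ is a general point of
$\Delta_1$, which gives the codimension statement.

Away from the tails, the base locus is cut out by the lines through the
images of the chosen cusps. A cusp is the only point of $X'$ over its image
in $\PP^2$. The line through two cusps contains the image of no component,
so it meets $X'$ nowhere else by degree. Three cusps occur only on an
irreducible rational quartic, which has no other singularity.
\end{proof}

\subsection{Marked points}

Write $\Bs(X)$ for the base locus of $H^0(\omega_X)$ regarded as a space of
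sections of $\omega_X(\Sigma)$.

\begin{lemma}\label{L:Yn}
There are open substacks $\cY_n\subset\cG_n$ such that $\cY_{n+1}$ is the
universal curve over $\cY_n$. They are irreducible, normal and Gorenstein,
and agree with $\cM_{3,n}$ outside loci of codimension at least two in both.
For $X\in\cY_n$, the set $\Bs(X)$ is a union of marked points, separating
nodes, and smooth rational components that meet the rest of $X$ only in
separating nodes.
\end{lemma}

\begin{proof}
The iterated universal curves are flat with Gorenstein fibres over $\cY_0$,
which gives the second sentence. We must embed them in $\cG_n$. Work on a
chart of the universal curve over $\cY_n$. It carries a family $X$ with an
additional section $p$, whose ideal we denote by $I$.

By relative duality, $I^\vee$ is an extension of a line bundle $\mathcal N$
on $p$ by $\cO_X$, and it commutes with base change. Away from $\Sigma$ put
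$X^+=\Proj\Sym I^\vee$, with the section $p^+$ defined by $\mathcal N$. Near
$\Sigma$ use Knudsen's stabilization \cite{Knu}. This defines
$q:X^+\to X$.

Let $p$ be a singular point of a fibre, with local ring
$(\cO,\mathfrak m)$. Then $I^\vee=\End(\mathfrak m)=\cO+\cO\zeta$, and we
may take $\zeta$ injective. Consider the maps
$\Sym^jI^\vee\to\End(\mathfrak m)\times k[s]$ given by $1\mapsto(1,1)$ and
$\zeta\mapsto(\zeta,s)$. They show that $\Sym^{j-1}I^\vee\to\Sym^jI^\vee$ is
injective with cokernel $k$. So in the family $\Sym^jI^\vee$ is an iterated
extension of $\cO_X,\mathcal N,\dots,\mathcal N^j$, and $X^+$ is flat. The
fibre acquires a $\PP^1$ and is smooth at $p^+$. Away from $p^+$ it is
defined by
\[
\cO[s]/(as-\zeta(a):a\in\mathfrak m).
\]
This is the unprojection of a Gorenstein subscheme of codimension one in a
Gorenstein scheme, so it is Gorenstein \cite[Theorem 1.5]{PR}. The same
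description gives $Rq_*\cO=\cO$, and $q_*\cO(p^+)=I^\vee$ away from
$\Sigma$. The identity
\begin{equation}\label{E:crepant}
\omega_{X^+}(\Sigma)=q^*\omega_X(\Sigma)
\end{equation}
holds for stable curves, hence everywhere, since the total space is normal.
Thus $\omega_{X^+}(\Sigma+p^+)$ is ample.

We recover $(X,p)$ functorially from $X^+$ through the section ring of
\eqref{E:crepant}, so the map to $\cG_{n+1}$ is a monomorphism. High powers
of \eqref{E:crepant} have no $H^1$. Any infinitesimal deformation of a fibre
$X^+$ therefore contracts to a deformation of $(X,p)$. Away from $\Sigma$,
the direct image of $\cO(p^+)$ is an extension of $\cO_p$ by $\cO$ that is
non-split on the closed fibre, so it is $I^\vee$. The resulting map to
$\Proj\Sym I^\vee$ is an isomorphism, because it is one on the closed fibre.
Near $\Sigma$ Knudsen's theorem applies. So the monomorphism is \'etale, and
is an open immersion.

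Finally $\Bs(X^+)=q^{-1}\Bs(X)\cup\{p^+\}$, and the last assertion follows
from Lemma~\ref{L:Yn} for $n$ and Lemma~\ref{L:Y0} by induction.
\end{proof}

Let $X_i\in\cY_i$ be the image of $X\in\cY_n$. We call $X_0$ the \emph{core}
of $X$. All the $X_i$ have the same Hodge bundle. Let $\ka_0$ be the class
$\ka$ of the core, and put
$\psi_i'=p_i^*\omega_{X_{i-1}}(p_1+\dots+p_{i-1})$. The class $\psi'_i$ is
nef on $\cM_{3,n}$, there are evaluation maps $\E\to\psi_i'$, and
\[
\ka=\ka_0+\psi_1'+\dots+\psi_n'.
\]
By Lemma~\ref{L:Yn}, tautological bundles have the same sections and satisfy
the same identities on $\cY_n$ as on $\cM_{3,n}$.

\subsection{Three covariants}

For a ternary quartic $g$, let $J(g)=g^{5/2}D^3(g^{1/2})$, where $D^3$ is
the tensor of third derivatives. It is a covariant, cubic in $g$, and it
vanishes exactly on squares. The kernel of its differential at $Q^2\ne0$
consists of the $F$ with $D^3(F/Q)=0$, that is, the multiples of $Q$. Hence
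\emph{$J$ cuts out the smooth variety of nonzero squares
scheme-theoretically}.

On $\cY_0$ we define three tensors in $\E$ with coefficients in $\ka_0$:
\begin{itemize}
\item $T_1=\det(\Sym^2\E\to\pi_*\omega^2)$, a section of $\ka_0-3\la$;
\item $T_2(\eta_1\wedge\eta_2)=\langle\eta_1,\eta_2\rangle$, the resultant,
which is a quartic form on $\bigwedge^2\E$;
\item $T_3=J(T_2)/T_1^2$.
\end{itemize}
For type $(2,4)$ we have $T_1=h$ and $T_2=Q^2-h^2F$ up to units, so $T_3$ is
regular there.

To examine $\Delta_1$, apply the proof of Lemma~\ref{L:Y0} to
$g=g_0+O(u^4)$, where $g_0=x_0^2x_2^2+\cdots$ is a general quartic with a
cusp at $(1,0,0)$. In passing from $X'$ to $X$, both $\ka_0$ and $\la$ drop
by the divisor of $u$. Hence, up to units,
\[
T_1=u^2,\qquad T_2=u^{-1}g(x_0,ux_1,ux_2)=u\,(x_0^2x_2^2+O(u)).
\]
So $J(T_2)=O(u^4)$, and $T_3$ is regular on all of $\cY_0$.

\subsection{Families of degree zero}

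\begin{lemma}\label{L:rigid}
Let $X\to B$ be a family in $\cY_n$ over a smooth connected projective
curve. Suppose that $\E$ is semistable of degree zero and $\ka\cdot B=0$.
Then all fibres are isomorphic. If $\E$ is trivialized, the isomorphisms can
be chosen to respect the trivialization.
\end{lemma}

\begin{proof}
Let $\cT$ be the Tannakian category of semistable bundles of degree zero on
$B$. It is closed under extensions and under quotient bundles of degree
zero.

The log canonical bundle is nef on each surface $X_i$. Indeed, on a curve
not contained in $\Bs$ it receives a nonzero map from $\E$. It is
numerically trivial along marked points and persistent nodes, and the
rational components in $\Bs$ form families of stable pointed curves. Thus
$\ka_0$ and the $\psi_i'$ have nonnegative degree, and hence degree zero.

The bundles $R_m=\pi_*\omega_{X_0}^m$ therefore have degree zero. We claim
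that $R_m\in\cT$ for $m\gg0$.

Suppose first that $T_2\not\equiv0$. As a section of an object of $\cT$ it
vanishes nowhere, so all cores have type $(2,4)$. The map $\Sym^2\E\to R_2$
is either an isomorphism, or has as kernel a line subbundle whose square is
spanned by $T_2$ and so has degree zero. In both cases $R_2\in\cT$. As $\E$
and $R_2$ generate the canonical ring, the claim follows.

Now let $T_2\equiv0$, and suppose that $V\subset R_m$ is semistable of
positive slope. Let $Z$ be an irreducible component of $X_0$ with its
reduced structure, and let $f$ be the fibre class. If $V$ were nonzero on
$Z$, then $jm\,\omega-f$ would be effective on $Z$ for $j\gg0$. This is
impossible, because $\omega$ is nef and $\omega^2\cdot Z=0$. So the cores
are non-reduced and have a tail.

The corresponding curves $X'$ must then be double covers of a pair of lines,
non-reduced over one line and with a cusp over the other. The second line
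gives a ruled surface $Z\subset X_0$ on which $\omega$ has fibre degree one.
The attaching section $q\subset Z$ has $\omega\cdot q=0$, so
$\omega^2\cdot Z=0$ gives $q^2=0$. Pinching $q$ to a cusp therefore gives a
family $X'$ with $\E_{X'}\in\cT$ and $\ka_0\cdot B=0$. The sections in $V$
are supported on the non-reduced component, so $V$ embeds in
$\pi_*\omega^m_{X'}$. That bundle lies in $\cT$ by the first case. This
contradiction proves the claim.

By \eqref{E:crepant}, adding the point $p_i$ extends the direct image of the
$m$th log canonical power by powers of $\psi_i'$. Hence
$\pi_*\omega_X(\Sigma)^m\in\cT$ for $m\gg0$. Multiplication, the residues at
the $p_i$, and a trivialization of $\E$ are morphisms in $\cT$. On a
finitely generated tensor subcategory the fibre functors at any two points
of $B$ are isomorphic. This gives the required isomorphism of fibres. The
residues ensure that it acts on forms by pullback, and not by a multiple of
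pullback.
\end{proof}

\section{GIT of framed curves of genus three}

\subsection{Stability computation via lattices}

Let $K=\bigcup_m k((t^{1/m}))$, with valuation ring $R$ and $\val t=1$. In
this section $C$ is a smooth non-hyperelliptic $n$-pointed curve of genus
three over $K$. Models are defined over finite extensions of $k[[t]]$. Since
such curves are dense, they suffice for the valuative tests of regularity,
separatedness and properness below.

Let $\HH$ be the union of the metrized dual graphs of all semistable models
of $C$, with an infinite leg for each marked point. Let $S_i\subset\HH$ be
the graph of the stable model of $(C,p_1,\dots,p_i)$, and put $S=S_n$. The
\emph{tube} of a closed subset of the special fibre of a model is the set of
points of $\HH$ that specialize into it. A \emph{disc} is the tube of a
smooth point of a semistable model. Its boundary point is its \emph{root}.

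An extension of $\omega_C(\Sigma)$ to a line bundle on a model determines a
piecewise linear function $\varphi$ on $\HH$. On any sufficiently large
semistable model the bundle is $\omega(\Sigma+\sum_v\varphi(v)[v])$, where
$v$ runs over the components of the special fibre. We only use bundles that
are nef on that fibre. Their degrees on the components form a positive
measure $\mu(\varphi)$. The difference $\mu(\varphi)-\mu(\varphi')$ is the
sum of the outgoing slopes of $\varphi-\varphi'$. So by the maximum
principle, $\varphi\ge\varphi'$ holds everywhere as soon as it holds on
$\supp\mu(\varphi)$. The Deligne pairings differ by
\begin{equation}\label{E:energy}
\langle\varphi,\varphi\rangle-\langle\varphi',\varphi'\rangle
=\int(\varphi-\varphi')\,\bigl(\mu(\varphi)+\mu(\varphi')\bigr).
\end{equation}
The stable model gives $\varphi_{st}=-\dist(\cdot,S)$. The same conventions
apply with fewer marked points, or none.

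For $\eta\in H^0(C,\omega_C)$, let $-\ell_\eta(v)$ be the order of $\eta$
along $v$ as a section of the relative dualizing sheaf; compare \cite{BN}.
The slope of $\ell_\eta$ from $v$ towards a point $x$ of that component is
$-1-\operatorname{ord}_x\tilde\eta$, where $\tilde\eta$ is the rescaled
reduction of $\eta$. The function $\ell_\eta$ is convex on edges, and has
slope at most $-1$ going into any disc.

A \emph{lattice} is a free $R$-submodule $\La\subset H^0(C,\omega_C)$ of
rank three. A model $X$ has a Hodge lattice $\La_X=H^0(\omega_X)$. That of
the stable model is $\La_0=\{\eta:\ell_\eta\le0\}$. Put
\[
a=a_\La=\max_{\eta\in\La}\ell_\eta,\qquad N=N_\La=\{a\ge0\},\qquad
\varphi_\La=\max(a,\varphi_{st}).
\]
The function $a$ describes the extension of $\omega_C$ generated by $\La$.
Its measure $\mu_\La$ has mass four and records the zeros of a general
element of $\La$. So a disc that $a$ enters with slope $-s$ has mass $s-1$.
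Likewise a connected component $N'$ of $N$ has mass
\begin{equation}\label{E:mass}
\mu_\La(N')=2g(N')-2-\sum(s-1).
\end{equation}
Here $g(N')$ counts loops and genera of vertices, and $-s\le-1$ runs over
the slopes of $a$ in the directions leaving $N'$. In particular $g(N')\ge1$.

The stable model gives a norm on the fibre at $C$ of each tautological line
bundle, with $\log|t|=-1$. For a model $X$ in $\cY_n$, let $\ka(X)$,
$\psi_i'(X)$, and so on, be the logarithm of the norm of a generator defined
by $X$. Define $\la(\La)$ in the same way from $\det\La$. Let $T_j(\La)$ be
the largest $\log|\cdot|$ of a coefficient of $T_j$ in a basis of $\La$. Put
\begin{gather*}
\theta_i(\La)=\max_{\eta\in\La}\log|\eta(p_i)|_{\psi_i'},\qquad
\Psi_i=\max(0,\theta_i),\qquad \Psi=\sum_i\Psi_i,\\
\En(\La)=\langle\varphi_\La,\varphi_\La\rangle
-\langle\varphi_{st},\varphi_{st}\rangle,\qquad \rho=T_2-T_1 .
\end{gather*}
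Note that $T_2(\La)$ is $\langle a,a\rangle$ measured against the unpointed
stable model. Replacing $\La$ by $t^{-\sigma}\La$ adds
$\sigma,3\sigma,9\sigma,8\sigma,6\sigma$ to $a,\la,T_1,T_2,T_3$
respectively, and subtracts $\sigma$ from $\rho$. Stability will be governed
by the function
\[
\Phi=\max(\En,\ T_1+\Psi,\ T_2+\Psi,\ T_3+\Psi).
\]
It is nonnegative, and $\Phi(\La_0)=0$.

\begin{lemma}\label{L:model}
Let $X$ be a model in $\cY_n$ and $\La=\La_X$. Then $\omega_X(\Sigma)$ has
function $\varphi_\La$. At a point $v\in\supp\mu(\varphi_\La)$ we have
$\varphi_\La(v)\ge0$, with equality if and only if the image of $v$ is a
reduced component of the special fibre. Moreover
\[
\Psi_i(\La)=\psi'_i(X),\qquad \Phi(\La)=\En(\La)=\ka(X).
\]
If the core has type $(2,4)$, then $a\ge0$ on $S_0\cup\supp\mu_\La$,
$T_2(\La)=\ka_0(X)$ and $\rho(\La)=\val h$.
\end{lemma}

\begin{proof}
Let $\varphi_X$ be the function of $\omega_X(\Sigma)$. At a point of
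$\supp\mu(\varphi_X)$ it is the order of the conductor of $X$. This gives
the assertion on signs for $\varphi_X$. The maximum principle gives
$\varphi_X\ge\varphi_{st}$, and so $\varphi_X\ge\varphi_\La$. Outside the
tube of $\Bs$ we have $\varphi_X=a$.

Near $\Bs$ the model is semistable. So on that tube $-\varphi_X$ is the
distance to the graph formed by the nodes, marked points and components in
$\Bs$. The nodes are separating, and by ampleness each side of one has
positive genus or a marked point. Hence this graph lies in $S$, and
$\varphi_X\le\varphi_{st}$ on the tube. Thus $\varphi_X=\varphi_\La$ and
$\En(\La)=\ka(X)$.

The same result for $X_{i-1}$ gives $\Psi_i(\La)=\psi_i'(X)$. Since $T_j$ is
regular, $T_j(\La)\le\ka_0(X)$, and so $\Phi(\La)=\ka(X)$. For the last
sentence apply the above to the core, whose dualizing sheaf is generated by
$\La$.
\end{proof}

A basis of any lattice $\La$ embeds $C$ in $\PP^2_K$, with a primitive
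equation $g$. The Hodge lattice of the plane model $g=0$ is proportional to
$\La$ and has $\rho=0$. So it is $t^{-\rho(\La)}\La$. Similarly, suppose
that $\rho=\rho(\La)>0$ and $g=Q^2-t^{2\rho}F$ with $Q,F$ integral. Then
$\La$ is the Hodge lattice of
\begin{equation}\label{E:ci}
t^\rho y=Q,\qquad y^2=F.
\end{equation}
Since $\cY_n\to\cY_0$ is proper, a model in $\cY_0$ lifts uniquely to
$\cY_n$.

\begin{lemma}\label{L:T}
\textup{(1)} Every lattice satisfies
$T_3\ge T_2+2\max_{\supp\mu_\La}(-a)$.

\textup{(2)} If $\rho(\La)<0$, then $\En=T_2+\Psi<T_1+\Psi=\Phi$ at $\La$.
\end{lemma}

\begin{proof}
(1) After scaling we may assume $T_3=T_2$, and must show $a\ge0$ on
$\supp\mu_\La$. If $\rho\le0$, apply Lemma~\ref{L:model} to the plane model.
If $\rho>0$, then $\val J(g)=2\rho$, so $g$ is a square modulo $t^{2\rho}$.
Apply Lemma~\ref{L:model} to \eqref{E:ci}.

(2) We have $T_3-T_2\le2\rho<0$ and $T_2<T_1$, so only the first equality
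needs proof. The plane model shows that $N\supset S_0\cup\supp\mu_\La$. Thus
$\varphi_i=\max(a,-\dist(\cdot,S_i))$ equals $a$ on $N$ and
$-\dist(\cdot,N\cup S_i)$ off $N$. In particular $\varphi_0=a$.

Take a large semistable model in which the component of
$\HH\setminus(N\cup S_{i-1})$ leading to $p_i$ is the tube of a smooth
point. On it the bundles $\mathcal L_i$ of the $\varphi_i$ satisfy
$\mathcal L_i=\mathcal L_{i-1}(p_i)$, and $p_i^*\mathcal L_i$ is trivialized
by the residue. Hence
$\langle\mathcal L_i,\mathcal L_i\rangle
=\langle\mathcal L_{i-1},\mathcal L_{i-1}\rangle\otimes p_i^*\mathcal L_{i-1}$.
The last factor contributes $\Psi_i$. Now sum over $i$.
\end{proof}

\subsection{Lattices that come from curves}

The \emph{saturation} of $\La$ is
\[
\La^\sharp=\{\eta:\ \ell_\eta\le\max(a_\La,0)\}\supset\La+\La_0 .
\]
The inequality need only be checked at the vertices of one large model, so
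$\La^\sharp$ is a lattice. It has the same function $\max(a,0)$ as $\La$. We
call $\La$ \emph{saturated} if $\La=\La^\sharp$.

\begin{prop}\label{P:sat}
\textup{(1)} A saturated lattice with $\rho\ge0$ is the Hodge lattice of a
model in $\cY_n$.

\textup{(2)} A model in $\cY_n$ is determined by its Hodge lattice.
\end{prop}

\begin{proof}
We may forget the marked points. Each separating edge $e$ of $S_0$, which we
take to be closed, has on one side a genus one piece $O_e$, either a vertex
or a loop. Contract the corresponding tail of the stable model to a cusp
\cite{HH}. Some global form $\xi_e$ generates the dualizing sheaf at that
cusp, since normalizing the cusp lowers the genus. It satisfies
$\ell_{\xi_e}=|e|-\dist(\cdot,O_e)$ on the tube of the cusp, and
$\ell_{\xi_e}\le0$ elsewhere.

If $\La\supset\La_0$, then $N$ contains the pieces $O_e$ and all of $S_0$
outside the separating edges. By convexity $e\setminus N$ is an interval.
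When it is nonempty, let $u_e$ be its length and $z_e$ its end farther from
$O_e$. Let $U_e$ be the component of $\HH\setminus\{z_e\}$ containing $O_e$.
Let $\zeta_e$ be $\xi_e$ rescaled so that $\ell_{\zeta_e}(z_e)=0$. Then
$\ell_{\zeta_e}\le0$ outside $U_e$.

(1) We use induction on the number of separating edges not contained in $N$.

\emph{Suppose that $N\supset S_0$}, so that $N$ is connected. If $\rho=0$ we
take the plane model, so let $\rho>0$. Take a large semistable model mapping
to $\PP(\La)$. Let $Z\subset\PP^2_k$ be the image of its components that lie
in $N$. The set $Z$ is connected. It also spans the plane. Otherwise a
primitive $\eta\in\La$ would have $\ell_\eta<a$ on $N$, and
$t^{-\epsilon}\eta$ would lie in $\La^\sharp$.

Over a reduced component of the reduction $\bar g$ we have $a=-\rho<0$. So
$Z$ is a union of multiple components of $\bar g$. It follows that $Z$ is a
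reduced conic and $\bar g$ is the square of its equation. Write
$g=Q^2-t^{2\tau}F$ with $\tau$ maximal. Then $\bar F$ is nonzero on some
component of $Z$, and the model $t^\tau y=Q$, $y^2=F$ is generically smooth
over that component. Hence $a=\tau-\rho$ at every vertex mapping onto it.
One such vertex lies in $N$. So $\rho\le\tau$, and \eqref{E:ci} applies.

\emph{Suppose that $e\not\subset N$}, and drop the index $e$. The component
of $N$ containing $O$ has genus one, and it equals $N\cap U$. By
\eqref{E:mass} it has no mass, and all slopes leaving it equal $-1$. So
$a-\ell_\zeta$ is constant on it, and
\begin{equation}\label{E:onU}
\max(a,0)=\max(\ell_\zeta-u,0)\quad\text{on }U.
\end{equation}
Put $\La'=(\La+R\zeta)^\sharp$. Then $a'=\ell_\zeta$ on $U$, and
$\max(a',0)=\max(a,0)$ outside $U$. Also $N'\supset N\cup e$. Since
$a'(z)=0$ and $z\in S_0$, we have $\rho(\La')\ge0$. By induction
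$\La'=\La_{X'}$ for some model $X'$.

The measure $\mu(\varphi_{\La'})$ vanishes on $U$. So $U$ specializes to a
single point $x$ of $X'$, at which $\zeta$ generates $\omega$. The functions
$\varphi_{\La'}\ge\varphi_\La$ agree at $z$, and their slopes into $U$ are
$1$ and $0$. So $z$ is not contracted in $X'$. By Lemma~\ref{L:model},
$\zeta$ vanishes on every non-reduced component of the special fibre. Hence
that fibre is reduced at $x$, and $X'$ is normal there. The tube of $x$ is
then connected, so it is $U$, and $x$ is unibranch. The generator $\zeta$
has a double pole on the branch, so $x$ is an ordinary cusp. It does not lie
on a tail, because the node of that tail would give $a'<0$ somewhere on $e$.

Write $X'$ near $x$ as $y^2=x^3+Ax+B$. Stable reduction shows that
\[
\min(\val A/4,\ \val B/6)=\dist(z,O)\ge u.
\]
We can therefore blow up as in Lemma~\ref{L:Y0}, with parameter $t^u$, and
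obtain a model $X$ in $\cY_0$. By \eqref{E:tail}, $\La'/\La_X\simeq R/t^u$
is generated by $\zeta$. The form $t^u\zeta$ generates $\omega_X$ on the new
tail away from its node, and $a_{\La_X}\le0$ on the tube of that node. So
\eqref{E:onU} and saturation give $\La_X\subset\La$. Conversely
$t^s\zeta\in\La$ forces $s\ge u$. Hence $\La_X=\La$.

(2) Suppose first that $X$ has type $(2,4)$. The lattice determines $g$ and
$\rho=\val h$. If $\rho=0$, it generates the canonical ring. If $\rho>0$,
then $g$ determines $Q$ modulo $h^2$ up to a unit. Hence it determines the
ring generated by $\La$ and $y=Q/h$.

In general, Lemma~\ref{L:model} shows that the nodes of the tails of $X$
correspond to the nonempty intervals $e\setminus N$, and have thicknesses
$u_e$. Let $X'$ be the model obtained by contracting the tails. The form
$\zeta_e$ generates $\omega_{X'}$ at the corresponding cusp, and is a
section of $\omega_X$ away from that cusp. By \eqref{E:tail},
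$\La_{X'}=\La_X+\sum R\zeta_e$. Thus $\La_X$ determines $X'$ and the $u_e$,
and these determine $X$.
\end{proof}

\subsection{Unstable lattices}

The main estimate says that saturating raises $\Phi$ by at most twice the
increase in $\la$.

\begin{lemma}\label{L:key}
Let $d=\la(\La^\sharp)-\la(\La)$. If $\rho(\La^\sharp)\ge0$, then
$\Phi(\La)\ge\Phi(\La^\sharp)-2d$.
\end{lemma}

\begin{proof}
Let $X$ be the model with lattice $\La^\sharp$. Mark the objects attached to
$\La^\sharp$ with $\sharp$, and put $\beta=a^\sharp-a$. Then
$0\le\beta\le d$ and $\beta=0$ on $N$. Also $\varphi^\sharp=\varphi_\La$ on
$S\cup N$.

A point of $N^\sharp\setminus S$ is a limit of points where $a=a^\sharp>0$,
so it lies in $N$. By Lemma~\ref{L:model}, $\mu(\varphi^\sharp)$ is
therefore supported on $S\cup N$. The complement of $S\cup N$ is a union of
discs. On those with root in $S$, both $\varphi^\sharp$ and $\varphi_\La$
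equal $\varphi_{st}$. Call the others \emph{free}. They contain no marked
point, and each has the same mass for $\mu(\varphi_\La)$ as for $\mu_\La$.
Let $m$ be their total mass. By \eqref{E:energy},
\[
\Phi(\La)\ge\En(\La)\ge\En(\La^\sharp)-md=\Phi(\La^\sharp)-md .
\]
This settles the case $m\le2$.

Suppose $m\ge3$. By \eqref{E:mass}, $N$ is connected of genus three. So
$N=N^\sharp\supset S_0$, and the core of $X$ has type $(2,4)$. Hence
$\mu_{\La^\sharp}$ is supported on $N$, we have
$a^\sharp=-\dist(\cdot,N)$ off $N$, and
$\Phi(\La^\sharp)=(T_2+\Psi)(\La^\sharp)$. Write
$\mu_\La=v_1+v_2+v_3+v_4$ with $v_1,v_2,v_3$ in free discs. By
\eqref{E:energy},
\[
T_2(\La^\sharp)-T_2(\La)=\sum_j\beta(v_j).
\]

The term $\Psi_i$ can change only if $p_i$ lies in a disc $D$ of
$\HH\setminus N$ of positive mass. Such a disc contains $v_4$ and no other
$v_j$. Only the first marked point in $D$ matters. Indeed, the leg of a
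later $p_i$ leaves $S_{i-1}$ at a point where $a^\sharp<0$, so that
$\theta_i(\La^\sharp)<0$. On $D$ the function $\beta$ has slope one from the
root to $v_4$, and is locally constant elsewhere. So $\Psi$ changes by at
most $\dist(v_4,N)$.

Put $\tau=\max_j(-a(v_j))>0$. For every $j$ we have
$\beta(v_j)+\dist(v_j,N)\le\tau$. Use this for $j=3,4$, and
$\beta(v_j)\le d$ for $j=1,2$. We get
\[
(T_2+\Psi)(\La)\ge\Phi(\La^\sharp)-2d-2\tau .
\]
By Lemma~\ref{L:T}(1), $(T_3+\Psi)(\La)\ge\Phi(\La^\sharp)-2d$.
\end{proof}

\begin{prop}\label{P:min}
Let $c>2$, and let $\La$ minimize $\Phi-c\la$. Then $\La$ is saturated. If
$\rho(\La)<0$ and $c<3+n/3$, then one of the following holds:
$n\ge4$ and $c=4$; $n=5$ and $13/3\le c\le9/2$; or $n\ge6$ and $c>4$.
\end{prop}

These are the exceptional cases of Theorem~\ref{T:1}, written in terms of
$c$.

\begin{proof}
If $\rho(\La^\sharp)\ge0$, Lemma~\ref{L:key} gives $d=0$. Otherwise
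$\La^\sharp=t^{-\sigma}\La_X$, where $\sigma>0$ and the core of $X$ is a
plane model. Near $\supp\mu_{\La^\sharp}$ we have $a=a^\sharp>0$. Hence
$\mu_\La=\mu_{\La^\sharp}$, and $a=a^\sharp$ everywhere. So $\La$ and
$\La^\sharp$ have the same $T_2$ and $\Psi$. The term $T_1+\Psi$ and
Lemma~\ref{L:T}(2) give
\[
(\Phi-c\la)(\La)\ge(\Phi-c\la)(\La^\sharp)+(c-3)d .
\]
Since $\Psi_1(\La^\sharp)=\Psi_1(\La_X)+\sigma$, the term $T_2+\Psi$ gives
\[
(\Phi-c\la)(\La)\ge(\Phi-c\la)(\La_X)+(9-3c)\sigma+cd .
\]
The first inequality shows $d=0$ if $c>3$, and the second if $c\le3$.

Now let $\rho(\La)<0$ and $\gamma=c-3$. The difference $T_1-3\la$ does not
depend on the lattice, so $\La$ is a local minimum of $\Psi-\gamma\la$.
Group the marked points into $r$ \emph{clusters} according to their
reductions in $\PP(\La)$. The first point of each cluster has
$\theta_i(\La)\ge\sigma>0$. We perturb $\La$ in four ways.
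\begin{enumerate}
\item[(a)] Multiplying $\La$ by $t^\epsilon$ gives $r\le3\gamma$.
\item[(b)] Passing to the sublattice of colength $\epsilon$ that lowers
$\theta_1$ by $\epsilon$ gives $\gamma\ge1$.
\item[(c)] Dividing one basis vector by $t^\epsilon$ shows that at least
$\gamma$ marked points reduce to points off any given line.
\item[(d)] Dividing two basis vectors by $t^\epsilon$ shows that at least
$2\gamma$ marked points lie outside any given cluster.
\end{enumerate}
By (b), $c\ge4$, and hence $n\ge4$. If $1<\gamma<4/3$, then (a) and (c)
force three clusters of at least two points each, so $n\ge6$. If $n=5$, then
$r\le4$ by (a). Some cluster then has at least two points, and (d) gives
$\gamma\le3/2$.
\end{proof}

\subsection{The quotient}\label{S:quot}

Let $G=GL_3$, and let $\mathcal F$ be the frame bundle of $\E$ over
$\cM_{3,n}$. A $K$-point of $\mathcal F$ over $C$ spans a lattice. We claim
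that for every rational $\epsilon>0$ there are an integer $m$ and a finite
dimensional $G$-module $V\subset H^0(\mathcal F,m(1+\epsilon)\ka)$ with
\begin{equation}\label{E:V}
m\Phi=\max_{s\in V}\log|s| .
\end{equation}
Such functions are closed under maxima, so we treat the terms of $\Phi$
separately. We may always multiply by the sections of a free multiple of
$\ka$, since this does not change the right hand side.

Let $\epsilon'>0$ be small. The class $\psi_i'+\epsilon'\ka$ is ample. For
divisible $m$, take the sections of $m(\psi_i'+\epsilon'\ka)$, together with
the products of sections of $m\epsilon'\ka$ and monomials of degree $m$ in
the frame, evaluated at $p_i$. These compute $m\Psi_i$. Products with the
coefficients of $T_j$ then compute $m(T_j+\Psi)$. Likewise
$\omega(\Sigma)+\epsilon'\ka$ is ample on the universal curve, and the same
recipe gives sections that generate the bundle of $m\varphi_\La$. The
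resultants of pairs of them compute $m^2\En$. This proves the claim.

Fix one $V$. Let $\overline F$ be the normalization in $k(\mathcal F)$ of
the closure of the image of $\mathcal F$ in $\M\times\PP(V^*)$. The map is
generically finite, because $T_2/T_1$ determines the frame up to finite
ambiguity. Write $\cO(1)=m(\bar\ka+\epsilon\ka_{st})$, where $\ka_{st}$ is
pulled back from $\M$.

By \eqref{E:V}, a generator of $\bar\ka$ along an arc has
$\log|\cdot|=\Phi$. Applying \eqref{E:V} for other values of $\epsilon$
shows that $\bar\ka+\epsilon\ka_{st}$ is semiample for all $\epsilon>0$.
Since $\bar\ka$ is ample over $\M$, all these classes are ample.

Put $\bar L=\bar\ka-c\la$, where $\la$ is now a character of $G$. Let
$W=W(c)$ be the semistable locus of $\bar L+\epsilon\ka_{st}$. It does not
depend on $\epsilon$, by the Hilbert--Mumford criterion. So $\bar L$
descends to a nef $\mathbb Q$-line bundle on the projective variety
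$\Gamma=W\git G$.

An invariant section $s$ of $m(\bar L+\epsilon\ka_{st})$ satisfies
$\log|s(C)|\le m(\Phi-c\la)(\La)$ for every $\La$. Equality holds exactly
when $s$ is nonzero at the limit point of $(C,\La)$. Together with
semistable replacement this gives the following criterion, when the
$K$-point is semistable:
\begin{equation}\label{E:KN}
\text{the limit of }(C,\La)\text{ lies in }W
\iff\La\text{ minimizes }\Phi-c\la .
\end{equation}

Let $W'\subset W$ be the common zero locus of the sections in $V$ that
compute $\En$. It is closed and invariant. By Lemmas \ref{L:model} and
\ref{L:T} and Propositions \ref{P:sat} and \ref{P:min}, a minimizer has its
limit in $W'$ if $\rho<0$. Otherwise its limit is outside $W'$, and it is
the Hodge lattice of a model in $\cY_n$.

\section{Modular interpretation of the log canonical models}

\subsection{The birational range}\label{S:range}

Put $c_1=19/6$, $c_2=7/2$, and $c_n=3+n/3$ for $n\ge3$. For $n\le7$ these
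correspond to the $\alpha_n$ of the introduction, and for $n\ge8$ we have
$c_n>11/2$. Let $[i,j,l]$ be the determinant of the evaluations of $\E$ at
$p_i,p_j,p_l$. For $n=1$, $n=2$ and $n\ge3$ respectively,
\[
T_1^3\operatorname{Hess}(T_2)(p_1),\qquad T_1\,T_2(p_1,p_1,p_2,p_2),\qquad
T_1^3\prod_{i\in\mathbb Z/n}[i,i+1,i+2]
\]
are nonzero sections of multiples of $L_{c_n}$. So $L_c$ is big for $c<c_n$.
These sections also bound $\Phi-c_n\la$ from below for general $C$. Since
$\Phi\ge0$, the Hilbert--Mumford criterion gives $W(c)\ne\emptyset$ for
$0\le c\le c_n$.

A general pencil of quartics through $r\le7$ general points, marked at these
points, has
\begin{equation}\label{E:pencil}
\la=3,\qquad\ka=9+r,\qquad\psi_i=1 .
\end{equation}
Hence $L_{c_n}$ is not big for $3\le n\le7$.

For $n\le2$ take a general constant curve. If $n=1$, let
$\eta_0,\eta_1,\eta_2$ vanish to orders $0,1,2$ at $p_1$. The lattice
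$\langle t^{-1}\eta_0,t^{-2}\eta_1,t^{-3}\eta_2\rangle$ has $\rho=0$, and
its model has $(\ka,\la)=(19,6)$. If $n=2$, let $\eta_2$ vanish at both
points. Then $\langle t^{-1}\eta_0,t^{-1}\eta_1,t^{-2}\eta_2\rangle$ gives
$(\ka,\la)=(14,4)$. A section of $mL_c$ that is nonzero at the curve is
regular on these models, so $c\le c_n$. This proves the table.

From now on $2<c<c_n$ and $c\le11/2$.

\subsection{The graph}

\begin{lemma}\label{L:sections}
Let $s\in H^0(\cM_{3,n},mL_c)$, and let $\La$ minimize $\Phi-c\la$. Then
$\log|s(C)|\le m(\Phi-c\la)(\La)$.
\end{lemma}

\begin{proof}
If $\rho(\La)\ge0$, this holds because $s$ is regular on $\cY_n$. So let
$\La=t^{-\sigma}\La_X$, where $\sigma>0$ and the core of $X$ is a plane
model. Put $\gamma=c-3$. The base locus on the special fibre of $X$ consists
of marked points and trees of rational curves. Let $r(\tau)$ be the number
of its edges and legs at distance $\tau$ from the rest of the curve. The
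first marked point beyond each of them has
$\theta_i(t^{-\tau}\La_X)>0$, and the others do not. By
Lemma~\ref{L:T}(2),
\[
(\Phi-c\la)(\La)=(\ka-c\la)(X)-\int_0^\sigma(3\gamma-r(\tau))\,d\tau .
\]
The function $r$ is nondecreasing, so minimality gives
$r(\tau)\le3\gamma<8$ for $\tau<\sigma$. We must show that $s$ vanishes
along the arc $X$ to order at least $m$ times the integral.

Let $u_e$ be the smoothing parameters of the nodes of the trees, including
the attaching nodes. Formally near the special fibre, $\cY_n$ is the product
of the affine space of the $u_e$ and the locus where they vanish. The core
depends only on the second factor. Setting $u_e=0$ for the edges at distance
$\tau$ therefore defines a reduced stratum. Its general point is a smooth
quartic with $r(\tau)$ special points, some of which carry rational tails.

This stratum is covered by the pencils \eqref{E:pencil} with constant tails.
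On them $L_c$ has degree $r(\tau)-3\gamma$, and the conormal bundle of the
stratum is a sum of copies of $\cO(1)$. So $s$ vanishes along the stratum to
order at least $m(3\gamma-r(\tau))$. Thus every monomial $\prod u_e^{I_e}$
occurring in $s$ satisfies
\[
\sum_{e\text{ at distance }\tau}I_e\ \ge\ m(3\gamma-r(\tau)).
\]
Integrating over $0<\tau<\sigma$ gives the required bound on
$\sum I_e\val u_e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:2}, part (1)]
By Lemma~\ref{L:sections} and \eqref{E:KN}, every section of $mL_c$ is a
regular invariant section of $m\bar L$ on the normal variety $W$.
Conversely, such a section satisfies $\log|s|\le m\min(\Phi-c\la)\le0$, so
it is regular on $\cM_{3,n}$. Hence $(\Gamma,\bar L)$ and $(\M,L_c)$ have
the same section ring in divisible degrees.

It follows that $\Gamma\to\M$ is birational and that $\bar L$ is big. A nef
and big divisor with finitely generated section ring on a normal projective
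variety is semiample \cite[Theorem 2.3.15]{Laz}. We obtain a birational
morphism $\Gamma\to\M(\alpha)$. Since $\bar L+\epsilon\ka_{st}$ is ample,
$\Gamma$ is finite over the graph.
\end{proof}

\subsection{The good moduli space}\label{S:gms}

Let $P\subset\M(\alpha)$ be the image of $W'$. It is closed, and by
Proposition~\ref{P:min} it is empty outside the exceptional cases. It is
always a proper subset. Indeed, if $C$ has general reduction, then $\La_0$
minimizes $\Phi-c_n\la$. A minimizer for $c$ contains $\La_0$ and satisfies
$0\ge\Phi-c\la\ge(c_n-c)\la$, so it equals $\La_0$.

\begin{proof}[Proof of Theorem~\ref{T:2}, parts (2) and (3)]
\emph{Step 1: comparison with $W$.}
Let $Y$ be the frame bundle of $\E$ over $\cY_n$. Its diagonal is affine,
and is proper by Proposition~\ref{P:sat}(2). So $Y$ is a separated
Deligne--Mumford stack. Let $\widetilde Y$ be the normalized graph of
$Y\dashrightarrow\overline F$. It is projective over $Y$, and $\ka=\bar\ka$
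on it by Lemma~\ref{L:model}.

By \S\ref{S:quot}, the map $\widetilde Y\to\overline F$ misses $W'$ and is
proper over $W\setminus W'$. On a complete curve in one of its fibres both
$\E$ and $\ka$ are trivial, so that curve is contracted in $Y$ by
Lemma~\ref{L:rigid}. Hence the fibres are finite. By normality,
$W\setminus W'$ is the coarse space of its preimage in $\widetilde Y$.

A point of $\widetilde Y$ lies over $W$ if and only if it lies over
$\cY_n(\alpha)$. One implication is the semiampleness of $\bar L$. For the
other, let $s$ be nonzero at the special fibre of a general smoothing $X$.
Then $\log|s|=m(\Phi-c\la)(\La_X)$. So $\La_X$ is a minimizer by
Lemma~\ref{L:sections}, and \eqref{E:KN} applies. Part (3) now follows from
variation of GIT for $W(c)$ \cite{Tha}.

\emph{Step 2: existence.}
Put $M^\circ=\M(\alpha)\setminus P$. Let $\cU\subset\cY_n(\alpha)$,
$\Gamma^\circ\subset\Gamma$ and $\mathcal W\subset[\widetilde Y/G]$ be its
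preimages. By Step 1, $\mathcal W\to\cU$ is representable, proper and
surjective, and $\mathcal W$ has good moduli space $\Gamma^\circ$.

By \cite[Theorem A]{AHLH}, a stack of finite type over $k$ with affine
diagonal has a separated good moduli space if and only if it is
$\Theta$-reductive and S-complete. This means that maps from
$\Theta_A\setminus0$ and $\overline{ST}_A\setminus0$ extend over $0$, for
discrete valuation rings $A$.

Given such a map to $\cU$, we can lift its generic point to $\mathcal W$
after extending $A$. By properness the whole map lifts. It extends over $0$
in $\mathcal W$, and hence in $\cU$. Since the diagonal is affine,
extensions are unique, also after flat base change. So the extension
descends to $A$.

Thus $\cU$ has a separated good moduli space $M'$. We have morphisms
$\Gamma^\circ\to M'\to M^\circ$. The first is surjective, so the second is
proper and birational. As $M^\circ$ is normal, it remains to show that a
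complete curve in $\Gamma^\circ$ of $\bar L$-degree zero is contracted in
$M'$.

\emph{Step 3: positivity.}
After a finite cover, such a curve lifts to a map $B\to[W/G]$. We may assume
that the Harder--Narasimhan slopes of $\E$ on $B$ are integers. They define
a one-parameter subgroup $\nu$ of $G$.

Embed $\overline F$ in $\PP(V')$ by $m(\bar L+\epsilon\ka_{st})$. The map
from $B$ is a line subbundle, of degree $-m\epsilon\,\ka_{st}\cdot B$, of
the bundle associated with $V'$. That bundle is filtered by the weights of
$\nu$, and the graded piece of weight $j$ is semistable of slope $j$. Let
$j$ be the lowest weight that occurs at the generic point of $B$. Then
\[
-\epsilon\,\ka_{st}\cdot B\le j/m\le0,
\]
where the second inequality holds by semistability of the point. Up to sign,
$j/m$ is a Hilbert--Mumford index, so it does not depend on $\epsilon$.
Hence $j=0$.

By semistability the component of weight zero is then nonzero at every point
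of $B$. It defines a second map $B\to[W/G]$, which has the same image in
$\Gamma$ and is fixed by $\nu$. Its rank three bundle is the associated
graded $\bigoplus\E_i$ of $\E$. Let $\mathcal A$ be a line bundle of degree
one on $B$. Because $\nu$ fixes the map, we may replace each $\E_i$ by
$\E_i\otimes\mathcal A^{-\operatorname{slope}(\E_i)}$ without changing the
map to $\Gamma$.

Lift the result to $\mathcal W$ after another finite cover. We obtain a
family in $\cU$ with $\E$ semistable of degree zero and $L_c\cdot B=0$. Thus
$\ka\cdot B=0$, and by Lemma~\ref{L:rigid} the image of $B$ in $M'$ is a
point.
\end{proof}

With Lemma~\ref{L:Yn}, this proves the positive part of Theorem~\ref{T:1}.

\subsection{The exceptional cases}

\begin{proof}[End of the proof of Theorem~\ref{T:1}]
Let $(n,c)$ be exceptional, and put $\gamma=c-3\in[1,5/2]$. We divide
$\{1,\dots,n\}$ into $r$ clusters and choose rational weights $w_i\in[0,1]$
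with three properties. The first index of each cluster has weight $1$, each
cluster has total weight at most $\gamma$, and $\sum w_i=3\gamma$. This is
possible with the following clusters:
\begin{itemize}
\item if $\gamma=1$, any three clusters;
\item if $n=5$ and $4/3\le\gamma\le3/2$, clusters of sizes $2,1,1,1$;
\item if $n\ge6$ and $\gamma\le2$, three clusters of size at least two;
\item if $2<\gamma<n/3$, six clusters of sizes as equal as possible.
\end{itemize}
Place the clusters at general points $q_1,\dots,q_r$ of the affine plane
$x_0\neq0$. This weighted configuration is semistable for $SL_3$.

\emph{Step 1: a chart around the zero quartic.}
Consider a quartic form $f$ and points $p_i$, where the first point $p$ of
each cluster satisfies $f(p)=0$. Write
$f(p+\delta)=A\delta_1+B\delta_2$, with $A,B$ polynomial in $p,\delta$ and
linear in $f$. For every other point $p_i=p+\delta$ of the cluster,
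introduce a parameter $\sigma_i$ and impose
\[
\delta=\sigma_i\,(B,-A).
\]
This implies $f(p_i)=0$. Let $z$ be a solution with $f=0$, with the clusters
at the $q_j$, and with distinct nonzero $\sigma_i$. Near $z$ the solutions
form a smooth variety $Z$ of dimension $15+n$. On $Z$ we have
\begin{equation}\label{E:delta}
p_i-p=(\sigma_i+O(f))\,\nabla f(p)^\perp,\qquad
\nabla f(p_i)=(1+O(f))\,\nabla f(p),
\end{equation}
where $O(f)$ denotes a matrix that vanishes when $f=0$.

Let $Z^\circ\subset Z$ be the locus where $f=0$ is a nodal curve, smooth at
the first point of each cluster. Its complement has codimension at least
two. By \eqref{E:delta}, after shrinking $Z$, the $p_i$ are distinct smooth
points over $Z^\circ$. The residue basis of differentials gives an injective
map $Z^\circ\to\mathcal F$, which is an open immersion by dimension. On
$Z^\circ$ the bundle $\la$ is trivialized by the frame, $\ka_0$ by $T_1$,
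and $\psi_i'$ by the value at $p_i$ of the form corresponding to $x_0$.
Sections of $mL_c$ thus become regular functions on $Z$.

\emph{Step 2: $Z\dashrightarrow\M(\alpha)$ is regular at $z$.}
Suppose that all these functions vanish at $z$. By finite generation, the
order of a section of $mL_c$ along an arc through $z$ is then at least a
fixed positive multiple of $m$.

Write $bL_c\sim_{\mathbb Q}\ka+D$ with $D$ effective. Take a general arc
through $z$, not contained in $D$. Along it $f=tf_0+\cdots$ with $f_0$
smooth. By \eqref{E:delta}, the stable limit is $f_0=0$ with one rational
tail, at distance one, for each cluster of at least two points. If $i$ is
not first in its cluster, our trivialization of $\psi_i'$ therefore has
stable norm one. For $m>0$ write
\[
(m+b)L_c=m(\ka_0-3\la)+m\Bigl(\sum w_i\psi_i'-\gamma\la\Bigr)
+\Bigl(\ka+m\sum(1-w_i)\psi_i'\Bigr)+D .
\]
We represent the summands by effective $\mathbb Q$-divisors. For the first
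we use $T_1$. For the second we use an $SL_3$-invariant that is nonzero at
the weighted configuration. Both have order zero along the arc. The third
summand is ample, so we may use a divisor that misses the stable limit. Its
order in our trivializations does not depend on $m$, because $w_i=1$ for the
first indices. So the total order stays bounded as $m\to\infty$. This is a
contradiction.

\emph{Step 3: no divisor through $z$ is contracted.}
A divisor contracted by $\M\dashrightarrow\M(\alpha)$ lies in the augmented
base locus of $L_c$. As $\ka$ is ample, it lies in the stable base locus of
$L_{c'}$ for every $c'>c$. The general point of a divisor of $Z$ is an
irreducible quartic with distinct marked points. Products of powers of $T_1$
with invariants of $n$ points show that it is outside the stable base locus
of $L_{c_n}$, unless more than $2n/3$ of the points are collinear.

This is impossible for $n\ge6$, and has codimension two for $n=5$. For $n=4$
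we have $c=4$. The section
\[
T_1^3\,T_2(p_1,p_1,p_2,p_2)\,[1,3,4]^2[2,3,4]^2
\]
of $4L_{17/4}$ is nonzero at a general curve with $p_1,p_2,p_3$ collinear.
By symmetry no collinearity divisor is contracted.

\emph{Step 4: the contradiction.}
Suppose that $\cU$ is as in Definition~\ref{D:modular}. Every prime divisor
of $\M(\alpha)$ is dominated by a divisor of $\cU$, whose general point is a
stable curve. So $\cU$ contains the general point of every divisor of
$\cM_{3,n}$ that is not contracted. By Step 3, $Z$ maps to $\cU$ outside
codimension two.

Let $(\mathsf S,z)$ be a general smooth henselian surface germ in $Z$. Then
$\mathsf S\setminus z$ maps to $\cU$, and $\mathsf S$ maps to $\M(\alpha)$
by Step 2. \'Etale locally on its good moduli space, $\cU$ is the quotient
of an affine scheme by a general linear group \cite[Theorem 4.12]{AHR}.
Vector bundles and regular functions extend over $z$. Hence our pointed
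quartics extend to a family $X\to\mathsf S$ in $\cG_n$. Its total space is
Gorenstein.

Write $f=af_1+bf_2$, where $a,b$ are local coordinates on $\mathsf S$. By
generality, the quartics $f_1$ and $f_2$ meet transversally at $z$. Consider
\[
X'=\{f_1=bw,\ f_2=-aw\}\subset\mathsf S\times\PP(1,1,1,4).
\]
It agrees with $X$ over $\mathsf S\setminus z$. Its central fibre consists
of sixteen lines through the vertex. Near the vertex we can solve for $a$
and $b$, so $X'$ has there a quotient singularity of type
$\frac14(1,1,1)$, which is not Gorenstein.

Since $af_1(p_i)+bf_2(p_i)=0$, the function $w=f_1(p_i)/b$ is regular on
$\mathsf S$. So the marked sections extend to $X'$ and avoid the vertex.
Thus $\omega_{X'/\mathsf S}(\Sigma)=\cO(1)(\Sigma)$ is $\mathbb Q$-Cartier
and relatively ample. Now $X$ and $X'$ are normal, isomorphic in codimension
one, and polarized by the same divisor. So they are isomorphic. This is
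impossible, since only one of them is Gorenstein.
\end{proof}

\section{Relation to other moduli spaces: pointed plane quartics}

For $n=0$ the last birational model is the GIT quotient of plane quartics,
which is reached at $c=8/3$ \cite{HL}. With marked points the corresponding
statement is the following.

\begin{prop}
If $c>(8+n)/3$, the core of every curve in $\cY_n(\alpha)$ is a plane
quartic. For $28/53<\alpha<5/9$, the model $\overline M_{3,1}(\alpha)$ is
the quotient by $SL_3$ of the universal quartic in $\PP^{14}\times\PP^2$,
polarized by $\cO(10-3c,1)$.
\end{prop}

\begin{proof}
Let $X$ be a general smoothing of a curve in $\cY_n(\alpha)$ whose core is
not a plane quartic. Then $T_1$ vanishes at the special fibre, so
$T_1+\Psi<\Phi$ at $\La_X$. Replacing $\La_X$ by $t^{-\epsilon}\La_X$ raises
each of the other terms of $\Phi$ by at most $(8+n)\epsilon$. For $\En$ this
follows from \eqref{E:energy}: the old measure has mass $4+n$, and the new
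one has mass at most four where the function has changed. Since $\La_X$ is a
minimizer, $3c\le8+n$.

For $n=1$ and $c>3$, the stack of pointed quartics therefore lies between
$\cY_1(\alpha)$ and $\cY_1$. By Theorem~\ref{T:2} all three have the same
sections of multiples of $L_c$. On pointed quartics these sections are the
invariants of the stated polarization.
\end{proof}

So the quotients in this range, which belong to the family studied by Jensen
\cite{Jen}, are the last birational log canonical models of
$\overline M_{3,1}$. A quartic marked at a singular point corresponds to the
Gorenstein curve $X^+$ of Lemma~\ref{L:Yn}.

\end{document}
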